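\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{On the number of ovals of a random real curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We equip the moduli space $\R M_g$ of real curves of genus $g$ with the
Riemannian volume of the Weil--Petersson metric. By using the codimension one
strata of its compactification, we prove that the number of ovals of a random
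real curve has order $\log g$, and that its real part has length at least a
constant times $g$. We also prove that $\vol(\R M_{g+1})/\vol(\R M_g)$ has
order $g$.
\end{abstract}

\maketitle

\section{Introduction}

The real part of a smooth real curve of genus $g$ consists of $r$ circles,
called ovals. By the theorems of Harnack and Klein, the possible values of $r$
are $0,\dots,g+1$. The moduli space $\R M_g$ of real curves therefore has many
connected components, all of dimension $3g-3$. In the space of stable real
curves, these components meet along strata which are moduli spaces of pointed
real curves (see \cite{liu,sep}). In genus zero, Ceyhan described this
stratification and used its codimension one strata to compute the first
Stiefel--Whitney class \cite{cey}.

The classification does not say which topological types are common and which
are rare. This question has been studied extensively for curves in a linear
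system, as a statistical form of Hilbert's sixteenth problem
\cite{gw1,gw2,gw3,ll}. For instance, a Kostlan random plane curve of genus $g$
has on average an order of $\sqrt g$ ovals, and maximal curves are
exponentially rare. On the moduli space of complex curves, the standard measure
is the Weil--Petersson volume. Its total mass is $(2g)!\,e^{O(g)}$
\cite{gr,st}, and Mirzakhani's estimates for it are the basis of the theory of
random hyperbolic surfaces \cite{mir}. These results use the symplectic form,
which vanishes on $\R M_g$. Norbury's substitute for the symplectic volume of
non-orientable surfaces has infinite mass and has to be regularized
\cite{ggo,gen,nor}. The Riemannian volume of the Weil--Petersson metric on
$\R M_g$ is canonical and finite. To our knowledge, its behavior in large genus
has not been determined before.

In this work we determine how this volume is distributed according to the
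number of ovals, up to constant factors. We prove that a random real curve of
genus $g$ satisfies
\[
c\log g\le r\le C\log g
\]
with probability at least $1-Cg^{-c}$. Its real part has hyperbolic length at
least $cg$, except with exponentially small probability. The curves with at
least a fixed proportion of the maximal number of ovals are superexponentially
rare. Moreover,
\[
cg\le \vol(\R M_{g+1})/\vol(\R M_g)\le Cg .
\]
Thus the real volume is $g!\,e^{O(g)}$, the square root of the complex volume
up to an exponential factor. The precise statement is Theorem \ref{main}.

We have no exact integration formula for this volume, and we use convexity in
its place. Geodesic length functions are convex, and we show that their
Laplacians along the real part grow linearly with the length. The divergence
theorem then bounds sums over the ovals by integrals over the codimension one
strata. These integrals are compared with integrals in genus $g-1$ through the
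forgetful morphism. The analytic input consists of the formulas of Gardiner,
Riera, Wolf and Wolpert for length functions. For complex curves, comparisons
of consecutive genera through the boundary strata appear in \cite{mir,st}.

The plan of the paper is the following. Section \ref{sec_complex} collects
estimates for the Weil--Petersson metric. In Section \ref{sec_real}, we
introduce the size of an oval and study the forgetful morphism. Section
\ref{sec_strata} treats the volume near the codimension one strata. In Section
\ref{sec_rec}, we prove a recursive inequality, and in Section \ref{sec_main}
we deduce the main theorem from it.

Throughout, $c$ and $C$ are positive constants which may change from line to
line. They never depend on the curve or on its genus. We write $A\asymp B$ for
$cB\le A\le CB$. All integrals over moduli spaces are taken in the orbifold
sense.

\section{Pointed complex curves and the Weil--Petersson metric}
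\label{sec_complex}

Curves may be disconnected. We remove the marked points from a pointed curve,
assume that each component of the resulting surface $X$ is hyperbolic, and give
$X$ its complete metric $\rho|dz|$ of curvature $-1$. We write $ds$ for length,
$dA$ for area and $D(z,R)$ for metric balls.

\subsection{Collars}
Let $\iota(z)$ be the minimum of $1$ and the injectivity radius at $z$. It
varies by a bounded factor on unit balls. Fix a small $\e>0$. A closed geodesic
is \emph{short} if its length is at most $\e$, and a point $z$ is \emph{thick}
if $\iota(z)\ge\e/2$. By a \emph{collar} we mean the standard collar of a short
geodesic. Its half-width $a$ is given by $\sinh a\,\sinh(\ell/2)=1$, where
$\ell$ is the length of the geodesic.

We use the following facts, valid for $\e$ small enough (see
\cite[Ch.~4]{bus}). Short geodesics are simple, and their collars have
half-width greater than $3$. The collars and the standard cusp regions are
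pairwise disjoint, and their boundary circles have length $\asymp1$. At
distance $d$ from the boundary of such a region, inside it, we have
$\iota\asymp e^{-d}$. The points with $d\le1$, and all points outside these
regions, are thick. The thick points fill at least a fixed proportion of the
area.

For a measure $\eta$ on $X$, with lift $\tilde\eta$ to the universal cover, put
\[
P\eta(z)=\int e^{-2d(\tilde z,u)}\,d\tilde\eta(u).
\]
The operator $P$ is symmetric, $P(dA)$ is a finite constant, and $P\eta$ varies
by a bounded factor on unit balls. If $\tilde\eta$ has bounded mass on unit
balls, then $P\eta$ is bounded. The function $P\eta$ is subharmonic at distance
greater than $1$ from the support of $\eta$. For a closed curve $\gamma$, we
write $P_\gamma=P(ds|_\gamma)$. For a closed geodesic of length $\ell_\gamma$,
we have $\int P_\gamma\,dA=C\ell_\gamma$. If $\gamma$ is short, then
$P_\gamma\le C$.

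\subsection{Length functions}
A tangent vector to the Teichm\"uller space is a harmonic Beltrami differential
$\mu=\bar\phi\rho^{-2}$, where $\phi$ is an integrable holomorphic quadratic
differential. Its Weil--Petersson norm is given by
$\|\mu\|^2=\int|\mu|^2dA$. The corresponding variation of the hyperbolic metric
has pointwise norm at most $C|\mu|$. In particular, for a closed geodesic
$\beta$,
\begin{equation}\label{first}
|d\log\ell_\beta(\mu)|\le C\sup\nolimits_\beta|\mu|.
\end{equation}
The Teichm\"uller norm of $\mu$ is at most $\sup|\mu|$, and the Teichm\"uller
metric is complete.

\begin{thm}[Gardiner, Riera, Wolf, Wolpert]\label{known}
Let $\gamma$ be a closed geodesic on a compact curve.

(i) $|\nabla\ell_\gamma|\le CP_\gamma$ pointwise on $X$.

(ii) If $\gamma$ is simple, then $\|\nabla\ell_\gamma\|^2\ge c\ell_\gamma$. If
$\gamma$ is short, then $\|\nabla\ell_\gamma\|^2\asymp\ell_\gamma$.

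(iii) $\Hess\ell_\gamma(\mu,\mu)\ge c\int|\mu|^2P_\gamma\,dA$.

(iv) If $\gamma$ is simple, then
$d\ell_\gamma(\mu)^2/(2\ell_\gamma)\le\Hess\ell_\gamma(\mu,\mu)
\le C\int|\mu|^2P_\gamma\,dA$.
\end{thm}

Part (i) is the termwise bound for Gardiner's series \cite{gar}. Part (ii)
follows from Riera's formula \cite{rie}. Parts (ii) and (iv) are stated in
\cite[\S1.2]{wol}. Wolf's formula \cite{wolf}, which holds for simple and
non-simple geodesics, expresses the Hessian as a fixed positive multiple of
$\int_\gamma(2-\Delta_X)^{-1}|\mu|^2ds$ plus a non-negative term. This gives
(iii), since the Green function of $2-\Delta$ on the hyperbolic plane is at
least $ce^{-2d}$.

\subsection{The Bergman density}
The \emph{density} of a complex space of harmonic Beltrami differentials is the
function $\sum|\mu_j|^2$ on $X$, where $(\mu_j)$ is a unitary basis of that
space. We denote the density of the whole tangent space by $B$. As in
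\cite{wol}, we treat the constant Fourier mode of a collar separately.

\begin{lem}\label{upperB}
(i) For every function $v\ge0$,
\[
\int Bv\,dA\le C\int v\,dA+2\sum_T\sup\nolimits_Tv ,
\]
where $T$ runs over the collars. The collars on whose unit neighborhood $v$ is
subharmonic contribute at most $C\int v\,dA$ to the sum.

(ii) If the quadratic differentials of a subspace have zero constant Fourier
coefficient on a collar $T$, then its density is at most $C$ on $T$.
\end{lem}

\begin{proof}
Where $\iota\ge c$, the mean value inequality gives $B\le C$. On a collar $T$,
take the conformal coordinate $\zeta\in[-R,R]+i\R/2\pi\mathbb Z$, and put
$u=R-|\operatorname{Re}\zeta|$. Then $1/\rho\le C(1+u)$, and
$\rho\asymp\iota\asymp1$ for $u\le1$. Write the quadratic differentials of a
unitary basis as a vector $\Phi(\zeta)d\zeta^2$, with constant term $\Phi_0$.
We have $|\Phi|\le C$ for $u\le1$, so Cauchy's estimates give
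$|\Phi-\Phi_0|\le Ce^{-u}$. Hence the density is at most
$C+2|\Phi_0|^2\rho^{-4}$. This proves (ii). In a cusp region there is no
constant term, so $B\le C$ there.

After a unitary change of basis, $\Phi_0$ has at most one non-zero entry. The
Fourier modes are orthogonal on $T$, so $\int_T|\Phi_0|^2\rho^{-4}dA\le1$. This
proves the inequality in (i). If $v$ is subharmonic near $T$, then $\sup_Tv$ is
attained at a point $p\in\partial T$ and is at most $C\int_{D(p,\e/4)}v\,dA$.
These discs have bounded overlap, since the collars are disjoint.
\end{proof}

\begin{lem}\label{lowerB}
For each $R$ there is $c(R)>0$ with the following property. If $z$ is thick and
$D(z,R)$ has area at least $7$, then $P(B\,dA)(z)\ge c(R)$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of such pairs $(X,z)$ for which the integral of
$B$ over $D(z,\e/4)$ tends to zero. Pass to a geometric limit $X_\infty$. Its
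area is at least $7$. The reproducing kernel for integrable holomorphic
quadratic differentials is the Poincar\'e series of the kernel of the disc
\cite[Ch.~III]{kra}, and $B$ is its pointwise norm on the diagonal. The terms
of this series are $O(e^{-2d})$, and the orbits near $\tilde z$ are uniformly
separated. The tails are therefore uniformly small, and the kernels converge.
Thus the kernel of $X_\infty$ vanishes on an open part of the diagonal, and so
it vanishes identically. The only hyperbolic surface without non-zero
integrable holomorphic quadratic differentials is the thrice punctured sphere,
whose area is $2\pi<7$.
\end{proof}

\section{Moduli of pointed real curves}
\label{sec_real}

\subsection{Real curves and the volume form}
A \emph{real curve} is a curve $X$ with an anti-holomorphic involution
$\sigma$. Its real part $\R X$ is geodesic. The real Teichm\"uller space is the
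fixed set of the isometry induced by $\sigma$, so it is totally geodesic. Its
tangent vectors are the $\sigma$-invariant $\mu$, and an orthonormal basis of
these is a unitary basis of the complex tangent space. We denote the Riemannian
volume of the real moduli spaces by $\vol$, and their Laplacian by $\Delta$.
Theorem \ref{known}(iii) gives
\begin{equation}\label{lap}
\Delta\ell_\gamma\ge c\int BP_\gamma\,dA .
\end{equation}
Each real moduli space has finite volume. Indeed, in a plumbing coordinate $t$
the metric is comparable to $|dt|^2/(|t|^2\log^3|1/t|)$ \cite{mas}, and this
gives finite length to the real $t$-axis and finite area to the $t$-disc.

A short geodesic which meets $\R X$ meets its conjugate, so it is
$\sigma$-invariant. It is either a \emph{short oval}, or it crosses $\R X$
orthogonally in two points. In the second case we call it a \emph{neck}.

\subsection{The size of an oval}
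The length of an oval tends to infinity when a neck on it is pinched. We use a
truncated length instead.

\begin{defn}
Let $\nu$ be the measure $\iota\,ds$ on $\R X$. The \emph{size} of an oval $O$
is $m_O=\nu(O)$, and the size of $X$ is $m=\nu(\R X)$. The \emph{thick length}
of a subset of $\R X$ is the length of its set of thick points.
\end{defn}

\begin{lem}\label{size}
(i) $P\nu\le C$, and $\nu(E)$ is at most $C$ times the area of the unit
neighborhood of $E$. In particular, $m\le C|\chi(X)|$.

(ii) An arc $I\subset\R X$ has thick length at least $c\nu(I)-C$, and
$\int_I\sqrt\iota\,ds\le C(1+\nu(I))$. An oval $O$ meets at most $Cm_O$ necks.
If $O$ is not short, then its thick length is at least $c(1+m_O)$.

(iii) Let $X$ be compact and $\gamma$ be $\sigma$-invariant. Then
$\sum_O|dm_O(\nabla\ell_\gamma)|\le C\ell_\gamma$.
\end{lem}

\begin{proof}
(i) The lifts of $\R X$ to the universal cover are disjoint mirrors, and the
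product of two of their reflections is a deck transformation. A point $p$ of
one mirror is therefore at distance at least $\iota(p)$ from all the others.
Hence the normal segments of length $c\iota(p)$ are disjoint, both in the cover
and in $X$. Both claims follow by comparing areas.

(ii) The real part meets a collar or a cusp region either in the core geodesic,
or in segments which run across it orthogonally to the boundary. On each such
segment, the measure $\nu$, the thick length and the integral of $\sqrt\iota$
are all $\asymp1$. The remaining real points are thick.

(iii) Along a real deformation with velocity $\mu$, the logarithmic derivative
of $\iota\,ds$ at $z$ is at most $C\sup_{D(z,1)}|\mu|$ in absolute value. For
$\mu=\nabla\ell_\gamma$, this is at most $CP_\gamma(z)$. Finally,
$\int P_\gamma\,d\nu=\int_\gamma P\nu\,ds\le C\ell_\gamma$.
\end{proof}

\subsection{Forgetful morphism}
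Let $X$ be a pointed real curve. Let $X'$ be obtained from $X$ by removing one
real point, two real points, or a conjugate pair of points. Write the volume
form at $X'$ as $J\,d\vol(X)\,ds$, $J\,d\vol(X)\,ds\,ds$ or $J\,d\vol(X)\,dA$,
respectively. Here $ds$ and $dA$ refer to the metric of $X$.

\begin{lem}\label{forget}
(i) For one real point $x$, we have $J\le C\sqrt{\iota(x)}$.

(ii) If the removed points are thick in $X$, then $J\ge c$.

(iii) The measures $\nu$ of $X$ and $\nu'$ of $X'$ differ by at most $C$ in
total variation.
\end{lem}

\begin{proof}
Write the metric of $X'$ as $e^h\rho|dz|$. On $X'$ we have $h\ge0$ and
$\Delta_Xh=e^{2h}-1$, so $h$ is subharmonic. By Gauss--Bonnet,
$\int2h\,dA\le\int(e^{2h}-1)\,dA\le4\pi$. Let $d$ be the distance to the
removed points. The Schwarz lemma gives $e^h\le\coth(d/2)$, and also
$e^{-h}\le Cd\log(2/d)$ for $d\le1$.

On the real cotangent space at $X$, consider the two forms
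\[
G(\phi)=\int|\mu|^2dA,\qquad G'(\phi)=\int|\mu|^2e^{-2h}dA,
\qquad \mu=\bar\phi\rho^{-2}.
\]
They are the cometrics of $X$ and $X'$. By the coarea formula, $J$ is the
product of $\det(G'/G)^{-1/2}\ge1$ and the density of the volume of the fiber.

(i) We choose neighborhoods $\Omega\subset\Omega'$ of $x$. If $x$ lies at depth
greater than $3$ in a collar or a cusp region, we take the bands of half-widths
$1$ and $2$ around the circle through $x$. Otherwise $\iota(x)\ge c$, and we
take the discs of radii $c/4$ and $c/2$. In both cases $\Omega'$ has area at
most $C\iota(x)$, the density $\rho$ is constant up to a bounded factor in the
standard coordinate of $\Omega'$, and $e^h\le C$ outside $\Omega$.

The circular means of $|\phi|^2$ are increasing on a disc and convex on a band.
Therefore
$\int_\Omega|\mu|^2dA\le C\int_{\Omega'\setminus\Omega}|\mu|^2dA$, and so
$G'\ge cG$. Furthermore,
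\[
\operatorname{tr}(1-G'/G)=\int B\,(1-e^{-2h})\,dA\le C
\]
by Lemma \ref{upperB}(i). Here we bound $1-e^{-2h}$ by $1$ on the boundedly
many collars within distance $1$ of $x$, and by $2h$ everywhere else. These two
facts give $\det(G'/G)\ge c$.

Take the coordinate vector field of $\Omega'$, normalized to have length one at
$x$, and cut it off in $\Omega'\setminus\Omega$. Its $\bar\partial$-derivative
is a bounded Beltrami differential supported in $\Omega'\setminus\Omega$. It
represents the motion of $x$ with unit speed. The harmonic representative has
the least $L^2$-norm, so the density of the fiber is at most
$C\sqrt{\iota(x)}$.

(ii) Let $x$ be a removed point, and use the disc model centered at $\tilde x$.
Let $\phi$ be the Poincar\'e series of $dz^2/z$. Its only pole on $X$ is $x$,
with residue $1$ in this coordinate. The orbit of $\tilde x$ is $\e$-separated,
so $|\mu|\le C(1+1/d)$ and $\int|\mu|\,dA\le C$. Hence
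$\int|\mu|^2e^{-2h}dA\le C$. A tangent vector of the fiber which moves $x$ with
velocity $\xi$ pairs with $\phi$ to a fixed multiple of
$\operatorname{Res}_x(\phi\xi)$. Its norm is therefore at least $c|\xi|$. This
holds for each removed point, so the density of the fiber is at least $c$.

(iii) By Lemma \ref{size}(i), both measures give bounded mass to the set
$\{d\le3\}$, since $\{d\le4\}$ has bounded area in both metrics. If $d(z)>3$,
then a loop at $z$ of length at most $2$ is essential in $X$ exactly when it is
essential in $X'$. At such points,
\[
0\le d\nu'-d\nu\le C\sup\nolimits_{D(z,1)}h\;d\nu\le CP(h\,dA)\,d\nu
\]
by subharmonicity. Finally, $\int P(h\,dA)\,d\nu=\int hP\nu\,dA\le C$.
\end{proof}

\section{Codimension one strata}
\label{sec_strata}

Let $U$ be the moduli space of pairs $(X,\alpha)$, where $X$ is a compact real
curve of a given topological type and $\alpha$ is a neck or a short oval. Put
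$S_t=\{\ell_\alpha=t\}\subset U$ for $0<t\le\e$. Let $S_0$ be the boundary
stratum on which $\alpha$ is pinched, with the Weil--Petersson metric of the
normalizations.

If $\alpha$ is an oval, then a point of $S_0$ is a real curve with a conjugate
pair of marked points. If $\alpha$ is a neck, then a point of $S_0$ is a real
curve with two real marked points $x,y$, together with one of the two real
smoothings of the node (compare \cite{cey}). If $x$ and $y$ lie on different
ovals, both smoothings merge these ovals. If they lie on the same oval, one
smoothing splits it into its two arcs between $x$ and $y$, and the other keeps
it connected. On $S_0$, the size $m_O$ of an oval $O$ of $X$ means the
$\nu$-measure of the arcs to which $O$ degenerates.

\begin{prop}\label{wall}
There is a map $\kappa:U\to S_0$ which changes the sizes of the ovals by at
most $C$ in total, and which satisfies
\[
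\kappa_*\vol_U\asymp\kappa_*\vol_{S_\e}\asymp\vol_{S_0}
\]
as measures on $S_0$.
\end{prop}

\begin{proof}
Put $\ell=\ell_\alpha$ and $N=\nabla\ell/\|\nabla\ell\|^2$. We have
$|N|\le CP_\alpha/\ell\le C/\ell$. By completeness of the Teichm\"uller metric,
the flow of $N$ gives diffeomorphisms $\kappa_t:S_\e\to S_t$ for $0<t\le\e$.

The logarithmic derivative of the Jacobian of $\kappa_t$ is the trace of
$\Hess\ell$ on $TS_t$, divided by $\|\nabla\ell\|^2$. It is non-negative. Let
$\mu$ be tangent to $S_t$, and consider the constant Fourier coefficient of its
quadratic differential on the collar of $\alpha$. This coefficient is real,
since $\sigma$ acts by $\zeta\mapsto\pm\bar\zeta$. Its real part is a non-zero
multiple of $d\ell(\mu)$, by Gardiner's formula. So it vanishes. The function
$P_\alpha$ is subharmonic on the unit neighborhoods of all other collars. By
Theorem \ref{known}(iv) and Lemma \ref{upperB}, the trace is at most
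$C\int P_\alpha\,dA\le C\ell$. The logarithmic derivative is thus bounded, and
\begin{equation}\label{levels}
(\kappa_t)_*\vol_{S_\e}\asymp\vol_{S_t}.
\end{equation}

At thick points, $P_\alpha\le C\int P_\alpha\,dA\le C\ell$. By the maximum
principle, this bound holds everywhere outside the collar of $\alpha$. A simple
closed geodesic $\beta$ disjoint from $\alpha$ does not enter this collar, so
$|d\log\ell_\beta(N)|\le C$ by \eqref{first}. Each flow line therefore
converges to a point of $S_0$ as $t\to0$. This defines $\kappa$. The claim on
sizes follows from Lemma \ref{size}(iii) and the geometric convergence of the
surfaces, since the part of the collar at depth greater than $d$ has
$\nu$-measure at most $Ce^{-d}$.

Near a point of $S_0$, we take as coordinates $\sqrt\ell$ and suitable
functions $\ell_\beta+\ell_{\sigma\beta}$ with $\beta$ disjoint from $\alpha$.
The Gram matrix of their gradients extends continuously to $S_0$. There it is
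block diagonal, and its second block is the cometric of $S_0$
\cite[\S1.3]{wol}. Hence $\vol_{S_t}\to\vol_{S_0}$ on compactly supported
continuous functions on $U\cup S_0$. Passing to the limit in \eqref{levels}
gives $\kappa_*\vol_{S_\e}\asymp\vol_{S_0}$. The remaining comparison follows
from $d\vol_U\asymp t^{-1/2}dt\,d\vol_{S_t}$.
\end{proof}

Let $Y$ be a compact real curve. We say that $(X,\alpha)$ is obtained by
\emph{opening a neck at} $x,y\in\R Y$, or by \emph{opening an oval at}
$x\in Y$, if $\kappa(X,\alpha)$ is the curve $Y$ marked at $x,y$, or at
$x,\sigma x$, respectively. The Euler characteristic decreases by $2$. Lemma
\ref{forget} and Proposition \ref{wall} give the following.

\begin{cor}\label{open}
The sizes of the ovals of $X$ differ by at most $C$ in total from the
$\nu$-measures of the corresponding arcs of $Y$. Over thick points, and for
each choice of smoothing, $\kappa_*\vol_U$ is at least
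$c\,d\vol(Y)\,ds\,ds$ for a neck, and at least $c\,d\vol(Y)\,dA$ for an oval.
\end{cor}

\section{A recursive inequality}
\label{sec_rec}

\subsection{Ovals and necks}
We fix a small constant $\delta\in(0,1)$, to be chosen in the next proof. A
\emph{weight} is a smooth non-increasing function $w:[0,\infty)\to(0,1]$ with
$|w'|\le\delta w$. We also take a parameter $\theta\in[0,\delta]$. The
constants below do not depend on $w$ or $\theta$.

\begin{prop}\label{stein}
Let $\mathcal M$ be the moduli space of compact real curves of a given
topological type, and let $S_0$ be its stratum of pinched necks $\alpha$. Then
\[
\int_{\mathcal M}e^{-\theta m}\sum_O(1+m_O)\,w(m_O)\le
C\int_{S_0}e^{-\theta m}\sum_{O\cap\alpha\ne\emptyset}w(m_O).
\]
\end{prop}

\begin{proof}
A \emph{gap} is a component $I$ of the complement of the necks in $\R X$. Put
$e_I=0$ if $I$ is a whole oval, and $e_I=1$ otherwise. We associate with $I$ a
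subset $I_0\subset I$ and a $\sigma$-invariant closed geodesic $\gamma$.

\emph{Case $e_I=0$.} Put $\gamma=I_0=I$. Either $\gamma$ is short or all of its
points are thick. In both situations $P_\gamma\le C$.

\emph{Case $e_I=1$.} The gap is an arc orthogonal to two necks
$\alpha,\alpha'$, which may coincide. Let $I_0$ be its part outside their
collars. It consists of thick points. Consider the loop $\gamma'$ which runs
along $I_0$, around the boundary circle of the collar at its end, back along
$I_0$, and around the circle at its other end. For a suitable choice of the
directions of the two circles, the geodesic $\gamma$ homotopic to $\gamma'$
satisfies
\[
\cosh\frac{\ell_\gamma}2=\cosh\frac{\ell_\alpha}2\cosh\frac{\ell_{\alpha'}}2
+\sinh\frac{\ell_\alpha}2\sinh\frac{\ell_{\alpha'}}2\cosh|I|
\ge1+2e^{|I_0|},
\]
where $|\cdot|$ denotes length. The involution reverses both circles, so it
preserves $\gamma$. We have
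$2|I_0|+1\le\ell_\gamma\le|\gamma'|\le2|I_0|+C$. A loop which is longer than its
geodesic by a bounded amount follows that geodesic at bounded distance in the
universal cover, provided that $\ell_\gamma\ge1$. The two parametrizations by
length then agree up to a bounded error. Hence $P_\gamma\asymp P_{\gamma'}$.

In both cases, Lemma \ref{size}(i) now gives
\begin{equation}\label{gap1}
cP(ds|_{I_0})\le P_\gamma\le C,\qquad
1+m_O\le C\sum_{I\subset O}(1+\ell_\gamma).
\end{equation}
We claim that
\begin{equation}\label{gap2}
\Delta\ell_\gamma\ge c(1+\ell_\gamma)-Ce_I .
\end{equation}
By Lemma \ref{size}(i), there is a constant $M\ge1$ such that the unit
neighborhood of any thick arc of $\R X$ of length $M$ has area at least $7$. If
$|I_0|\ge M$, then Lemma \ref{lowerB} applies at each point of $I_0$ with
$R=M+1$. By \eqref{lap} and \eqref{gap1},
\[
\Delta\ell_\gamma\ge c\int_{I_0}P(B\,dA)\,ds\ge c|I_0|\ge c(1+\ell_\gamma).
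\]
If $|I_0|<M$, then $\ell_\gamma\le C$. For $e_I=1$ it suffices that
$\Delta\ell_\gamma\ge0$. For $e_I=0$, Theorem \ref{known} gives
$\Delta\ell_\gamma\ge\|\nabla\ell_\gamma\|^2/(2\ell_\gamma)\ge c$. This proves
\eqref{gap2}.

Let $\mathcal G$ be the space of pairs $(X,I)$. It has finite volume, and the
homotopy class of $\gamma$ is locally constant on it. Consider the locally
Lipschitz function $\Psi=e^{-\theta m}w(m_O)$ on $\mathcal G$, where
$O\supset I$. By Lemma \ref{size}(iii),
$|d\log\Psi(\nabla\ell_\gamma)|\le C\delta\ell_\gamma$. We choose $\delta$ so
small that \eqref{gap2} implies
\begin{equation}\label{div}
\operatorname{div}(\Psi\nabla\ell_\gamma)\ge
\bigl(c(1+\ell_\gamma)-Ce_I\bigr)\Psi .
\end{equation}

We integrate \eqref{div} over $\mathcal G$. By \eqref{gap1}, the field
$\nabla\ell_\gamma$ has bounded Teichm\"uller norm. The Teichm\"uller metric is
complete, so there are compactly supported cutoff functions which increase to
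$1$ and whose Teichm\"uller Lipschitz constants tend to $0$. Hence there is no
contribution from infinity.

The boundary of $\mathcal G$ lies where a neck $\alpha$ of length exactly $\e$
meets the closure of $I$. Each pair $(X,\alpha)\in S_\e$ occurs there for at
most six gaps. The normal component of $\nabla\ell_\gamma$ is
$d\ell_\alpha(\nabla\ell_\gamma)/\|\nabla\ell_\alpha\|$, which is bounded by
\eqref{first} and Theorem \ref{known}(ii). Finally, each gap with $e_I=1$ ends
on a neck, and at most four gaps end on a given neck. Using \eqref{gap1}, we
conclude that the left side of the proposition is at most
\[
C\Bigl(\int_U+\int_{S_\e}\Bigr)\,
e^{-\theta m}\sum_{O\cap\alpha\ne\emptyset}w(m_O).
\]
The integrand changes by a bounded factor under $\kappa$, so Proposition
\ref{wall} completes the proof.
\end{proof}

\subsection{The recursion}
Pinching a neck may disconnect the curve. For this reason, let $\cE_n$ be the
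moduli space of compact real curves of Euler characteristic $-2n$, each of
whose components has genus at least $2$ and contains a real point. The
connected curves in $\cE_n$ have genus $n+1$. A curve in $\cE_n$ has at most
$3n$ ovals and at most $3n$ short geodesics. Let $\cE_{n,r}\subset\cE_n$ be the
part with $r$ ovals, and put
\[
L=\sum_O(1+m_O)=r+m\le Cn .
\]

\begin{prop}\label{rec}
Let $n\ge2$ and $W=w(0)+\dots+w(n)$. With all integrals taken against
$e^{-\theta m}d\vol$, we have
\begin{multline*}
\int_{\cE_{n,r}}\sum_O(1+m_O)\,w(m_O)\le
C\int_{\cE_{n-1,r+1}}\sum_{O,O'}(1+m_O)(1+m_{O'})\,w(m_O+m_{O'})\\
+CW\sum_{j=0}^3\int_{\cE_{n-1,r-j}}L .
\end{multline*}
\end{prop}

\begin{proof}
We estimate the integral over $S_0$ in Proposition \ref{stein}. Let $Y$ be the
normalization of the pinched curve, with marked points $x,y$. Its components
have positive genus and contain real points.

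Assume first that $Y\in\cE_{n-1}$. We forget $y$ and then $x$. By Lemma
\ref{forget}(iii), this changes the integrand by a bounded factor. By Lemmata
\ref{forget}(i) and \ref{size}(ii), the integral of $J$ over an arc $I$ is at
most $C(1+\nu(I))$. If $x$ and $y$ lie on different ovals $O,O'$, then $Y$ has
$r+1$ ovals and the merged oval has size $m_O+m_{O'}+O(1)$. This gives the first
term. If they lie on the same oval, then $Y$ has $r$ or $r-1$ ovals. The size
of each oval through the node is then at least the $\nu$-distance from $x$ to
$y$, minus $C$. Cutting the oval into arcs of $\nu$-measure $1$, we see that the
integral over $y$ is at most $CW$. The integral over $x$ gives a factor $CL$.

Two cases remain. In the first, the neck separates a component of genus $1$
from a component of genus at least $2$. In the second, it lies on a component
of genus $2$. In both cases we discard the components of $Y$ of genus $1$. They
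vary in finitely many moduli spaces, each of finite volume. What remains is a
curve in $\cE_{n-1,r-j}$, with $0\le j\le3$, which has at most one marked
point. These cases contribute at most $Cw(0)\int L$.
\end{proof}

\subsection{First estimates of the volumes}

\begin{lem}\label{crude}
(i) $c^nn!\le\vol(\cE_n)\le C^nn!$.

(ii) For each $\eta>0$ and all sufficiently large $n$, the curves in $\cE_n$
with $r\ge\eta n$ have volume at most $\eta^nn!$.
\end{lem}

\begin{proof}
(i) Take $\theta=0$ and $w=1$ in Proposition \ref{rec}, and sum over $r$. We
get $\int_{\cE_n}L\le Cn\int_{\cE_{n-1}}L$, which gives the upper bound.

For the lower bound, take $2n$ pairs of pants, each with the reflection which
preserves its three boundary circles. Pair the $6n$ circles in one of
$(6n-1)!!$ ways, and glue them compatibly with the reflections, with lengths
$\ell_i\in(0,\e]$. The $\ell_i$ are coordinates on the real Teichm\"uller
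space. By Hadamard's inequality, the volume form is at least
$\prod d\ell_i/\|\nabla\ell_i\|$, so each pairing gives volume at least $c^n$.
The glued circles are all the short geodesics of the curve. Hence a curve
admits at most $12^{2n}(2n)!$ such descriptions, and
\[
\vol(\cE_n)\ge\frac{c^n(6n-1)!!}{12^{2n}(2n)!}\ge c^nn! .
\]

(ii) Put $b(n,r)=\vol(\cE_{n,r})/n!$. Take $\theta=0$ and
$w(u)=1/(u+1/\delta)$. Then $W\le C\log n$, and the double sum in Proposition
\ref{rec} is at most $(r+1)L$. Therefore
\[
b(n,r)\le C\,b(n-1,r+1)+\frac{C\log n}r\sum_{j=0}^3b(n-1,r-j).
\]
Fix $q\ge1$ and put $A_n=\sum_rq^rb(n,r)$. We use the last inequality for
$r\ge q^3\log n$, and (i) for smaller $r$. This gives
\[
A_n\le C_0A_{n-1}+n^{q^3\log q}\,C_0^n,
\]
where $C_0$ does not depend on $q$. Thus $A_n\le(2C_0)^n$ for large $n$. It
remains to choose $q$ with $2C_0q^{-\eta}\le\eta$.
\end{proof}

\section{The number of ovals}
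\label{sec_main}

Let $\R M_g$ be the moduli space of all connected real curves of genus $g\ge2$,
including those without real points. Let $\Prob$ be the probability measure on
$\R M_g$ proportional to $\vol$. We can now prove our main result.

\begin{thm}\label{main}
There are constants $c,C>0$ such that the following statements hold for all
$g\ge2$.

(i) The number $r$ of ovals satisfies
\[
\Prob(c\log g\le r\le C\log g)\ge1-Cg^{-c},
\]
and $\Prob(r\ge t)\le g^C2^{-t}$ for all $t$. In particular, the expected
number of ovals is $\asymp\log g$.

(ii) The real part has hyperbolic length at least $cg$ with probability at
least $1-Ce^{-cg}$.

(iii) $cg\le\vol(\R M_{g+1})/\vol(\R M_g)\le Cg$.

Moreover, for each $\eta>0$, the probability $\Prob(r\ge\eta g)$ tends to zero
faster than any exponential function of $g$.
\end{thm}

We first work on $\cE_n$ with the measures
\[
q^re^{-\theta m}d\vol,\qquad q\in[1/2,2],\quad\theta\in[0,\delta].
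\]
Let $Z_n$ be the total mass, and let $\Prob_n$ and $\E_n$ be the corresponding
probability and expectation. Put $\lambda_n=Z_{n-1}/Z_n$. All estimates below
are uniform in $q$ and $\theta$. The density $q^re^{-\theta m}$ lies between
$c^n$ and $C^n$, and it changes by a bounded factor when a neck or an oval is
opened. By Lemma \ref{crude},
\begin{equation}\label{apriori}
Z_n\ge c^nn!,\qquad \Prob_n(r\ge\eta n)\le e^{-n}
\quad\text{for each $\eta>0$ and large $n$.}
\end{equation}

\subsection{Ratios of consecutive volumes}

\begin{lem}\label{ratio}
We have $\lambda_n\asymp1/n$, and $\E_nm\ge cn$ for large $n$.
\end{lem}

\begin{proof}
Put $F=\sum_O(1+m_O)e^{-\delta m_O}$, so that $F\le r/\delta$. Proposition
\ref{rec} with $w(u)=e^{-\delta u}$ gives
\begin{equation}\label{e1}
\E_nF\le C\lambda_n\E_{n-1}(L+F^2).
\end{equation}
Each short oval contributes at least $c$ to $F$. An oval can be opened at any
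non-real thick point, and these points have area at least $cn$. By Corollary
\ref{open},
\begin{equation}\label{e2}
n\lambda_n\le C_2\,\E_nF .
\end{equation}
Let $\Lambda$ be the thick length of the real part. The number of necks is at
most $CL$. We open a neck at two thick real points and count it with weight
$1/L$. Corollary \ref{open} gives $\lambda_n\E_{n-1}(\Lambda^2/L)\le C$. By
Lemma \ref{size}(ii) we have $L\le C(\Lambda+F)$. Since $F\le L$, this implies
$L\le C\Lambda^2/L+CF$. Hence
\begin{equation}\label{e3}
\lambda_n\E_{n-1}L\le C+C\lambda_n\E_{n-1}F .
\end{equation}

Put $f_n=1+\E_nF$ and $y_n=n\lambda_n$. By \eqref{apriori}, we have
$\E_{n-1}F^2\le o(n)f_{n-1}$. So \eqref{e1}--\eqref{e3} give
\begin{equation}\label{e4}
f_n\le C_1+\delta_ny_nf_{n-1},\qquad y_n\le C_2f_n,
\end{equation}
for a sequence $\delta_n\to0$. Choose $n_0$ such that $4C_1C_2\delta_n\le1$ for
$n\ge n_0$. If $n\ge n_0$ and $f_{n-1}\le2C_1$, then \eqref{e4} gives
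$f_n\le C_1+f_n/2$, so $f_n\le2C_1$. Thus this bound persists once it holds.

Suppose that it fails for all $n$ with $n_0\le n\le N$. Then
$f_n\le2\delta_ny_nf_{n-1}$ for these $n$, and
\[
1\le f_N\le f_{n_0-1}\prod_{n=n_0}^N2\delta_n\prod_{n=n_0}^Ny_n .
\]
The last product equals $N!\,Z_{n_0-1}/((n_0-1)!\,Z_N)$, which is at most $C^N$
by \eqref{apriori}. Since $\delta_n\to0$, this bounds $N$. We conclude that
$f_n\le C$ and $y_n\le C$ for all $n$.

Now $\E_{n-1}F^2=o(n)$, so \eqref{e1} and \eqref{e2} give $\E_{n-1}L\ge cn$ for
large $n$. Since $\E_nr=o(n)$, it follows that $\E_nm\ge cn$. Finally,
Proposition \ref{rec} with $w=1$ gives $\E_nL\le Cn^2\lambda_n$, and hence
$\lambda_n\ge c/n$.
\end{proof}

\subsection{Counting the ovals}

\begin{lem}\label{count}
We have $\E_nr\asymp\log n$ for large $n$.
\end{lem}

\begin{proof}
\emph{Upper bound.} Let $K\ge1$ be a constant to be chosen. On $\cE_{n,r}$, put
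$\tau=Kr/n$ and $H=\sum_Oe^{-\tau m_O}$. Since $m\le Cn$, Jensen's inequality
gives $H\ge e^{-CK}r$. For each $r$ with $\tau\le\delta/2$, we apply
Proposition \ref{rec} to the weight
\[
w(u)=\frac{e^{-\tau u}}{u+2/\delta}.
\]
The integrand on the left is at least $cH$, and $W\le C\log n$. Since
$(1+u)e^{-\tau u}\le1/\tau$, the double sum on $\cE_{n-1,r+1}$ is at most
\[
\frac{r+1}\tau\sum_Oe^{-\tau m_O}\le\frac{2n}K\sum_Oe^{-\tau m_O}.
\]
On this space, $H$ is defined with $\tau'=K(r+1)/(n-1)$. We have
\[
e^{-\tau u}-e^{-\tau'u}\le\tau'/\tau-1\le C/r,
\]
so $\sum_Oe^{-\tau m_O}\le H+C$. We sum over $r$ and use $\lambda_n\le C/n$:
\[
\E_nH\le\frac CK\,\E_{n-1}H+C\log n+3n\,\Prob_n\Bigl(r>\frac{\delta n}{2K}\Bigr).
\]
Here $C$ does not depend on $K$, so we may take $K=2C$. The last term is then
bounded by \eqref{apriori}. By induction $\E_nH\le C\log n$, and therefore
$\E_nr\le C\log n$.

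\emph{Lower bound.} By Lemma \ref{ratio}, the bound $m\le Cn$ and the first
part, a curve in $\cE_{n-1}$ has $m\ge c_1n$ and $r\le\sqrt n$ with probability
at least $c$. For such a curve, the ovals of size at least $c_1\sqrt n/2$ carry
at least half of $m$. Orient one of these ovals, take thick points $x,y$ on it,
and open a neck with the smoothing which splits the oval. One of the new ovals
has size $\nu([x,y])+O(1)$. On the other hand, Lemma \ref{size}(ii) gives
\[
\sum_{\text{necks }\alpha}\ \sum_{O\cap\alpha\ne\emptyset}\frac1{1+m_O}\le Cr
\]
on $\cE_n$. By the same lemma, the admissible points $x$ have total length at
least $cn$, and for each of them the integral of $1/(1+\nu([x,y]))$ over the
thick points $y$ is at least $c\log n$. Corollary \ref{open} now gives
$\E_nr\ge c\lambda_n\,n\log n\ge c\log n$.
\end{proof}

We have $q\,\partial_q\log Z_n=\E_nr$ and $\partial_\theta\log Z_n=-\E_nm$. We
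integrate these identities, and from now on we put $q=1$ and $\theta=0$. For
large $n$, Lemmata \ref{ratio} and \ref{count} give
\begin{equation}\label{moments}
\E_n2^r\le n^C,\qquad\E_n2^{-r}\le n^{-c},\qquad\E_ne^{-\delta m}\le e^{-cn}.
\end{equation}

\subsection{Connected curves}

\begin{lem}\label{connected}
The connected curves in $\cE_n$ have volume at least $cZ_n$.
\end{lem}

\begin{proof}
Let $A\subset\cE_i$ be a set of connected curves. The expected number of
components of a curve in $\cE_n$ which belong to $A$ is $\vol(A)Z_{n-i}/Z_n$,
where $Z_0=1$. For $i\le n/2$, this is at most $(Ci/n)^i$ by Lemmata
\ref{crude} and \ref{ratio}. If $\eta$ is a small enough constant, then the sum
of these bounds over $i\le\eta n$ tends to zero.

For $i>\eta n$ and small $c_1$, the curves in $\cE_i$ with $m\le c_1i$ have
volume at most $e^{-ci}Z_i$, by \eqref{moments}. A curve has at most $2^r$
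subsets of components, so $Z_iZ_{n-i}\le Z_n\E_n2^r\le n^CZ_n$. Hence the
expected number of components of this kind also tends to zero.

It follows that there are constants $p$ and $c_2$ with the following property.
For large $n$, with probability at least $1/2$, a curve in $\cE_n$ has at most
$\sqrt n$ ovals and at most $p$ components, each of size at least $c_2n$. By
Lemma \ref{size}(ii), the real part of each component then has thick length at
least $cn$.

On these curves we open $p$ necks in succession at thick real points. As long
as the curve is disconnected, we take the two points on different components.
Each step changes the sizes and the number of ovals by a bounded amount, so the
pairs of points always have measure at least $cn^2$. The resulting curves have
at most $Cn$ necks. By Corollary \ref{open}, each step multiplies the volume of
our set of curves by at least $cn$. We end with a set of connected curves in
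$\cE_{n+p}$ of volume at least $cn^pZ_n$. This is at least $cZ_{n+p}$ by Lemma
\ref{ratio}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $n=g-1$. By adjusting the constants, we may assume that $n$ is large. Let
$v$ be the volume of the curves in $\R M_g$ without real points. Opening an
oval on such a curve gives a curve in $\cE_{n+1}$ whose only oval is short, so
that $m\le1$. By Corollary \ref{open} and \eqref{moments},
$nv\le Ce^{-cn}Z_{n+1}$. Hence $v\le Ce^{-cn}Z_n$.

The rest of $\R M_g$ consists of the connected curves in $\cE_n$. By Lemma
\ref{connected}, $\vol(\R M_g)\asymp Z_n$. Thus (iii) follows from Lemma
\ref{ratio}, and the last assertion of the theorem follows from Lemma
\ref{crude}. Moreover, \eqref{moments} gives the following bounds for the
expectations on $\R M_g$:
\[
\E\,2^r\le g^C,\qquad\E\,2^{-r}\le Cg^{-c},\qquad\E\,e^{-\delta m}\le Ce^{-cg}.
\]
By Markov's inequality, the first two bounds give (i). The third gives (ii),
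since the length of the real part is at least $m$. \qed

\begin{rem}
Our method gives the order of the number of ovals, but not the leading
constant. The number of boundary components of a random ribbon graph is also
logarithmic, and their lengths follow a Poisson--Dirichlet law \cite{gam}. We
do not know whether $r/\log g$ converges in probability, or whether the sizes
of the large ovals obey such a law.
\end{rem}

\begin{thebibliography}{99}

\bibitem{bus} P. Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Birkh\"auser, 1992.

\bibitem{cey} \"O. Ceyhan, On moduli of pointed real curves of genus zero,
arXiv:math/0207058.

\bibitem{gam} A. Gamburd, Poisson--Dirichlet distribution for random Belyi
surfaces, \emph{Ann. Probab.} 34 (2006).

\bibitem{ggo} E. Garcia-Failde, P. Gregori and K. Osuga, Volumes of moduli
spaces of bordered Klein surfaces, arXiv:2511.21986.

\bibitem{gar} F. Gardiner, Schiffer's interior variation and quasiconformal
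mapping, \emph{Duke Math. J.} 42 (1975).

\bibitem{gw1} D. Gayet and J.-Y. Welschinger, Exponential rarefaction of real
curves with many components, \emph{Publ. Math. IH\'ES} 113 (2011).

\bibitem{gw2} D. Gayet and J.-Y. Welschinger, Lower estimates for the expected
Betti numbers of random real hypersurfaces, \emph{J. London Math. Soc.} 90
(2014).

\bibitem{gw3} D. Gayet and J.-Y. Welschinger, Betti numbers of random real
hypersurfaces and determinants of random symmetric matrices, \emph{J. Eur.
Math. Soc.} 18 (2016).

\bibitem{gen} M. Gendulphe, What's wrong with the growth of simple closed
geodesics on nonorientable hyperbolic surfaces, arXiv:1706.08798.

\bibitem{gr} S. Grushevsky, An explicit upper bound for Weil--Petersson volumes
of the moduli spaces of punctured Riemann surfaces, \emph{Math. Ann.} 321
(2001).

\bibitem{kra} I. Kra, \emph{Automorphic forms and Kleinian groups}, Benjamin,
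1972.

\bibitem{ll} A. Lerario and E. Lundberg, Statistics on Hilbert's sixteenth
problem, arXiv:1212.3823.

\bibitem{liu} C.-C. M. Liu, Moduli of $J$-holomorphic curves with Lagrangian
boundary conditions and open Gromov--Witten invariants for an
$S^1$-equivariant pair, arXiv:math/0210257.

\bibitem{mas} H. Masur, The extension of the Weil--Petersson metric to the
boundary of Teichm\"uller space, \emph{Duke Math. J.} 43 (1976).

\bibitem{mir} M. Mirzakhani, Growth of Weil--Petersson volumes and random
hyperbolic surfaces of large genus, \emph{J. Differential Geom.} 94 (2013).

\bibitem{nor} P. Norbury, Lengths of geodesics on non-orientable hyperbolic
surfaces, \emph{Geom. Dedicata} 134 (2008).

\bibitem{rie} G. Riera, A formula for the Weil--Petersson product of quadratic
differentials, \emph{J. Anal. Math.} 95 (2005).

\bibitem{st} G. Schumacher and S. Trapani, Estimates of Weil--Petersson volumes
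via effective divisors, \emph{Comm. Math. Phys.} 222 (2001).

\bibitem{sep} M. Sepp\"al\"a, Moduli spaces of stable real algebraic curves,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 24 (1991).

\bibitem{wolf} M. Wolf, The Weil--Petersson Hessian of length on Teichm\"uller
space, \emph{J. Differential Geom.} 91 (2012).

\bibitem{wol} S. Wolpert, Behavior of geodesic-length functions on
Teichm\"uller space, \emph{J. Differential Geom.} 79 (2008),
arXiv:math/0701556.

\end{thebibliography}

\end{document}
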